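# Monotone viscous mean-field games need not have classical solutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that second-order mean-field games with an increasing local coupling and smooth data can fail to have classical solutions. For every growth exponent $\gamma>1$ of the Hamiltonian and every coupling $m^\alpha$, there are stationary counterexamples in all dimensions $d\ge C(1+1/\alpha)$. Thus the restriction $\alpha\lesssim1/d$ in the known regularity theorems is necessary up to a constant. The Hamiltonian can be arbitrarily close to $|p|^\gamma/\gamma$. For $\gamma\ge2$ and $\alpha\ge1$, we also show that a smooth time-dependent potential can destroy classical solvability of the forward–backward system. In contrast, the stationary logarithmic problem is smooth for every $\gamma$ and $d$.

## 1. Introduction

Consider the stationary system of Lasry and Lions [LL] on $\mathbb T^d$:
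$$
-\Delta u+\mathcal H(x,Du)+\overline H=m^\alpha,\qquad \Delta m+\operatorname{div}\big(mD_p\mathcal H(x,Du)\big)=0,\qquad m\ge0,\quad \int m=1. \tag{S}
$$
Here $\mathcal H$ is smooth, strictly convex in $p$, and grows like $|p|^\gamma$. Write $\gamma'=\gamma/(\gamma-1)$. The basic regularity question is whether monotonicity of the coupling gives a classical solution for every $\alpha>0$.

**Previous results.** Pimentel and Voskanyan [PV] proved smoothness for $\alpha<\gamma'/d$, and Cirant [C] for $\alpha<\gamma'/(d-\gamma')$. The best general range is
$$\alpha<\frac{\gamma'}{d-2-\gamma'}\qquad(d>2+\gamma').$$
It is due to Goffi and Pediconi [GP], building on the maximal regularity theorem of Cirant and Goffi [CG1]. Kong [K] treats the endpoint for the model Hamiltonian with $\gamma>2$.

For time-dependent games with quadratic growth, the best range is $\alpha<2/(d-2)$ [CG2]. For the exactly quadratic Hamiltonian, the Hopf–Cole transform gives smoothness for all $\alpha$ and $d$ [CLLP].

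It has been conjectured that the restrictions on $\alpha$ are unnecessary; see [CG2, §1] and the survey [G]. In particular, the last open problem of [G] predicts that (S) has a smooth solution for all $\alpha$ and $d$ when $\mathcal H$ has quadratic growth. We disprove this.

**New results.** Fix a smooth radial function $H_\gamma$, with profile independent of $d$, such that $D^2H_\gamma>0$ and $H_\gamma(p)=|p|^\gamma/\gamma$ for $|p|\ge1$. Take $H_2=|p|^2/2$. Call $H\in C^\infty(\mathbb R^d)$ *$\eta$-close to $H_\gamma$* if it is even, $\gamma$-homogeneous on $\{|p|\ge1\}$, and
$$(1-\eta)D^2H_\gamma\le D^2H\le(1+\eta)D^2H_\gamma .$$

**Theorem 1.** *Let $\gamma>1$ and $0<\eta<1$. There is $C_0=C_0(\gamma,\eta)$ with the following property. If $\alpha>0$ and $d\ge C_0(1+1/\alpha)$, there are $H$, $\eta$-close to $H_\gamma$, a smooth vector field $W$ and a smooth potential $V$ such that (S) with*
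$$\mathcal H(x,p)=H(p)+W(x)\cdot p-V(x)$$
*has no classical solution.*

*It has a distributional solution that is smooth outside a set $\Sigma$, which is a point for even $d$ and a circle for odd $d$. Near $\Sigma$, both $W$ and $V$ vanish, and*
$$m\asymp \operatorname{dist}(\cdot,\Sigma)^{-\gamma'/\alpha},\qquad |Du|\asymp\operatorname{dist}(\cdot,\Sigma)^{1-\gamma'}.$$

These Hamiltonians satisfy assumptions A1–A4 of [PV], whose sign convention differs by $u\mapsto-u$. They also satisfy (H) and (H2) of [CG2]. For $d\ge2C_0$, counterexamples exist for every $\alpha\ge2C_0/d$. Together with [PV], this shows that **the regularity threshold for $\alpha$ has exact order $1/d$.**

**Theorem 2.** *Let $\gamma\ge2$, $\alpha\ge1$ and $d\ge2C_0$, and let $H$ be as in Theorem 1. For every $T>0$, every smooth positive probability density $m_0$ and every smooth $u_T$, there is $V\in C^\infty(\mathbb T^d\times[-T,T])$ such that*
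$$
\begin{cases}-u_t-\Delta u+H(Du)=m^\alpha+V(x,t),\\ m_t-\Delta m-\operatorname{div}(mDH(Du))=0,\\ m(-T)=m_0,\qquad u(T)=u_T\end{cases}\tag{P}
$$
*has no classical solution.*

Both theorems cover the linear coupling $m$ with $(1-\eta)I\le D^2H\le(1+\eta)I$.

For the coupling $\log m$, [PV] assumes $\gamma<2+1/(d-1)$. Removing this restriction is also listed as open in [G], and here the answer is positive.

**Theorem 3.** *Under A1–A4 of [PV], system (S) with $\log m$ in place of $m^\alpha$ has a smooth solution for every $\gamma>1$ and every $d$. It is unique up to adding a constant to $u$.*

We do not compute $C_0$. We also do not decide the exactly isotropic case with $\gamma\ne2$, or whether $V$ in Theorem 2 can be independent of time.

**Method.** In high dimension, the Laplacian acts on $O(n)\times O(n)$-invariant functions almost as a first-order operator. The limit system has a singular homogeneous solution for arbitrarily small anisotropy (§3). We make this solution exact by a small correction of $H$ (§4). Designing a nonlinearity around a homogeneous solution is familiar from elliptic systems [SY].

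Theorem 2 is proved by steering the game to the singular state. That argument combines the turnpike estimate of [CLLP] with a frequency iteration in the spirit of Lebeau and Robbiano [LR].

## 2. Homogeneous solutions

On $\mathbb R^{2n}$ put
$$S=\operatorname{diag}(I_n,-I_n),\qquad \phi(p)=\frac{Sp\cdot p}{|p|^2},\qquad H^\kappa(p)=\frac{|p|^\gamma}{\gamma}\kappa(\phi(p)).$$
Set
$$\mu=\gamma'/2,\qquad \varepsilon=1/n,\qquad \lambda=1/(\alpha n).$$

**Proposition 4.** *Let $\gamma>1$ and $\eta>0$. If $\varepsilon+\lambda$ is small enough, depending only on $\gamma$ and $\eta$, there is $\kappa\in C^\infty([-1,1])$ with $\|\kappa-1\|_{C^2}<\eta$ such that*
$$-\Delta u+H^\kappa(Du)=m^\alpha,\qquad \Delta m+\operatorname{div}(mDH^\kappa(Du))=0 \tag{1}$$
*has a smooth solution on $\mathbb R^{2n}\setminus\{0\}$. Here $m>0$ is homogeneous of degree $-\gamma'/\alpha$, and $Du\neq0$ is homogeneous of degree $1-\gamma'$.*

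We first reduce (1) to an ODE. Let $r=|x|$, $\xi=\phi(x)$ and $X=Sx-\xi x$. Then
$$x\cdot X=0,\quad |X|^2=r^2(1-\xi^2),\quad D\xi=2X/r^2,\quad \operatorname{div}X=-2n\xi,\quad SX=(1-\xi^2)x-\xi X.$$
Define $Ly=\xi y-\varepsilon(1-\xi^2)y'$. For functions $f,y$ of $\xi$,
$$\frac1{2n}\operatorname{div}\big(r^{-2s}(fx+yX)\big)=r^{-2s}\big((1-s\varepsilon)f-Ly\big).\tag{2}$$

With $a^{\gamma-1}=2/\alpha$, we seek
$$Du=a\,r^{-2\mu}\big(R(\xi)x+e(\xi)X\big),\qquad m^\alpha=2na\,r^{-2\mu}G(\xi),\qquad R<0<G.\tag{3}$$
The first field is a gradient if $R'=(1-\mu)e$. Indeed, take $u=ar^{2-2\mu}R/(2-2\mu)$ when $\mu\ne1$, and $u=a\big(R\log r+\frac12\int_0^\xi e\big)$ when $\mu=1$.

Put
$$P=R^2+(1-\xi^2)e^2,\qquad \varphi=\phi(Du)=\frac{\xi R^2+(1-\xi^2)e(2R-\xi e)}{P}.$$
Since $DH^\kappa(p)=|p|^{\gamma-2}\big(\kappa p+\frac2\gamma\kappa'(Sp-\phi p)\big)$, we have
$$H^\kappa(Du)=a^\gamma r^{-2\mu}h,\qquad DH^\kappa(Du)=\frac2{\alpha r^2}(Ax+BX),$$
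where $h=\gamma^{-1}P^{\gamma/2}\kappa(\varphi)$ and
$$
\begin{aligned}
A&=P^{\gamma/2-1}R\,\kappa(\varphi)+a_1\kappa'(\varphi),& a_1&=\tfrac2\gamma P^{\gamma/2-1}\big((\xi-\varphi)R+(1-\xi^2)e\big),\\
B&=P^{\gamma/2-1}e\,\kappa(\varphi)+b_1\kappa'(\varphi),& b_1&=\tfrac2\gamma P^{\gamma/2-1}\big(R-(\xi+\varphi)e\big).
\end{aligned}
$$
These are functions of $(\xi,R,e)$, and $h_e=(1-\xi^2)B$.

Let $j=G'/G+B$. Then
$$Dm+mDH^\kappa(Du)=\frac{2m}{\alpha r^2}\big((A-\mu)x+jX\big).$$
By (2), system (1) becomes the following system on $[-1,1]$:
$$R'=(1-\mu)e,\qquad G'=G(j-B),\tag{4}$$
$$Le=G+(1-\mu\varepsilon)R-\lambda h,\tag{5}$$
$$Lj=f_1:=(1-\varepsilon-\mu\lambda)(A-\mu)+\lambda(1-\xi^2)j(j-B).\tag{6}$$
The parameters $\alpha$ and $n$ enter only through $\varepsilon$ and $\lambda$.

## 3. The limit profile

Fix $\delta\in(0,1)$ so small that $\kappa_0(s)=(1+\delta s)^{\gamma/2}$ satisfies $\|\kappa_0-1\|_{C^2}<\eta/2$. In §§3–4, a bar denotes evaluation with $\kappa=\kappa_0$ along the following profile.

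**Lemma 5.** *For $\varepsilon=\lambda=0$ and $\kappa=\kappa_0$, system (4)–(6) has a solution $(\bar R,\bar e,\bar G,\bar j)\in C^\infty([-1,1])$ with $\bar R<0<\bar G$. It can be chosen so that, for some constant $K$, the following hold at $\xi=0$:*
$$\bar\varphi'>0,\qquad \bar a_1\ne0,\qquad |\bar A_e/\bar a_1|<K-1,\qquad \bar G\big(|\bar B_e|+K|\bar b_1|\big)<\mu/4.\tag{7}$$

**Proof.** Equation (5) reads $G=\xi e-R$. Let $Q=P(1+\delta\varphi)$. A direct calculation gives
$$\Phi:=A-\xi B-\mu=Q^{\gamma/2-1}(\delta e-G)-\mu .$$
Equation (6) is $\xi G'=G\Phi$, and $G'=\xi e'+\mu e$. It therefore suffices to solve
$$R'=(1-\mu)e,\qquad \xi^2e'=\mathcal F(\xi,R,e):=G\Phi-\mu\xi e,\tag{8}$$
and to set $j=G'/G+B$.

*Step 1: the root at $\xi=0$.* Let $e_*=(\mu/\delta)^{1/(\gamma-1)}$, and consider $\Phi(0,-g,e)$ for small $g>0$. It is negative when $\delta e\le g$. Otherwise $Q\asymp e^2$, so $\Phi\le Ce^{\gamma-1}-\mu$. Thus $\Phi<0$ on an interval $[0,c]$ independent of $g$.

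On $[c,2e_*]$, it converges in $C^1$ to $\delta e^{\gamma-1}-\mu$ as $g\to0$. Hence it has exactly one zero $e_0(g)$ in $[0,2e_*]$. At this zero $\Phi_e>0$, and $e_0(g)\to e_*$.

*Step 2: a continuous solution near $0$.* Fix a small $g_1>0$ and then a much smaller $\xi_1>0$. For $|\xi|\le\xi_1$ and $-R\in[g_1/2,2g_1]$, we have $\mathcal F<0$ at $e=0$ and $\mathcal F>0$ at $e=2e_*$. Thus $0\le e\le2e_*$ is preserved as $\xi$ decreases, on either side of $0$. Meanwhile $R$ changes by $O(\xi_1)$ and $G$ remains positive.

Solve (8) backwards from $(R,e)(\xi_1)=(-g_1,0)$. As $\xi\downarrow0$, $R$ tends to some $-g$ close to $-g_1$. By the sign of $\mathcal F$ and the divergence of $\int_0\xi^{-2}d\xi$, we also have $e\to e_0(g)$.

On the left, solve backwards from $(R,e)(-1/i)=(-g,e_0(g))$, and take a subsequential limit as $i\to\infty$. Every small interval centred at $e_0(g)$ is preserved while $|\xi|$ is small enough. The limit solution on $[-\xi_1,0)$ therefore tends to $(-g,e_0(g))$ at $0$.

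*Step 3: smoothness at $0$.* Suppose $e\in C^{s-1}$ near $0$, where $s\ge1$. Then $R\in C^s$. Differentiating (8) $s$ times shows that $y=e^{(s)}$ satisfies
$$\xi^2y'=p(\xi)\big(y-c(\xi)\big)\qquad(\xi\ne0),$$
where $p,c$ are continuous near $0$ and $p(0)=g\Phi_e>0$.

For $\tau>0$ and small $|\xi|$, it follows that
$$|y-c(0)|'\ge \frac{p(0)}{2\xi^2}|y-c(0)|\quad\text{whenever }|y-c(0)|\ge\tau .$$
This forces $y\to c(0)$ as $\xi\downarrow0$. As $\xi\uparrow0$, the only alternative is that $y$ grows exponentially in $1/|\xi|$ with constant sign. That is impossible because $e^{(s-1)}$ is bounded. Hence $e\in C^s$, and by induction $e$ is smooth.

*Step 4: continuation to $[-1,1]$.* The identity $\xi G'=G\Phi$ keeps $G$ positive. Also $e'<0$ wherever $e=0$.

For $\xi>\xi_1$ we therefore have $e<0$, $\Phi<0$ and $G'<0$. Since $(\xi^\mu e)'=\xi^{\mu-1}G'$, the function $\xi^\mu e$ is decreasing and bounded. So $R=\xi e-G$ stays in a compact subset of $(-\infty,0)$.

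For $\xi<-\xi_1$ we have $e>0$ and $|R|=G+|\xi|e\ge\xi_1e$. Hence $|R'|\le C|R|$. Again $e$ is bounded and $R$ stays in a compact subset of $(-\infty,0)$. The solution thus extends to both endpoints.

*Step 5: the inequalities (7).* Let $g\to0$. Then $(R,e)(0)\to(0,e_*)$, where $a_1=\frac2\gamma e_*^{\gamma-1}\ne0$. The values of $\bar A_e,\bar B_e,\bar b_1$ at $0$ remain bounded, while $\bar G(0)=g$. This gives the last three conditions.

Differentiating (8) at $0$ gives
$$g\big(\Phi_\xi+(1-\mu)e\Phi_R+\Phi_ee'\big)=\mu e .$$
Since $\Phi_e\to(\gamma-1)\mu/e_*$, we get $g\,e'(0)\to e_*^2/(\gamma-1)$. At $\xi=0$ we also have $\varphi_\xi\to-1$, $\varphi_R\to2/e_*$ and $\varphi_e/g\to2/e_*^2$. Therefore
$$\bar\varphi'(0)\to-1+2(1-\mu)+\frac2{\gamma-1}=\gamma'-1>0.\qquad∎$$

## 4. Proof of Proposition 4

The operator $L$ has a turning point at $\xi=0$, so solving (5) and (6) on all of $[-1,1]$ imposes compatibility conditions. We handle (5) by differentiating it. In (6), we absorb the error near $0$ into $\kappa$.

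Given (4), the derivative of (5) is
$$\mathcal Me=f_2:=G(j-B)-\mu(1-\mu)\varepsilon e-\lambda\big(h_\xi+(1-\mu)eh_R\big),\tag{9}$$
where
$$\mathcal My=-\varepsilon(1-\xi^2)y''+\beta y'+\mu y,\qquad \beta=(1+2\varepsilon)\xi+\lambda(1-\xi^2)B .$$

Fix $\sigma\in(0,1/5)$ such that (7) holds on $I=[-4\sigma,4\sigma]$, and let $O=\{\sigma\le|\xi|\le1\}$. For $\Lambda\ge2/\sigma$ and Lipschitz $y$, define
$$w=\exp(\Lambda\xi^2),\qquad [y]=|y|+\Lambda^{-1}|y'|,\qquad \|y\|=\operatorname{ess\,sup}\,[y]/w .$$

### 4.1. Linear estimates

**Lemma 6.** *Let $B$ range over a bounded set of Lipschitz functions. Let $\varepsilon+\lambda$ be small, depending on $\Lambda$ and on that set. Let $f$ be Lipschitz.*

*(a) The equation $\mathcal My=f$ has a unique bounded solution in $C^2(-1,1)$. If $[f]\le(\mu/3+\Lambda\xi^2/2)w$, then $\|y\|\le1$.*

*(b) The equation $Ly=f$ has a unique bounded solution on $O$, and $\|y\|\le(6/\sigma)\|f\|$.*

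**Proof.** (a) By scaling, assume the stated bound on $f$. Solve the Neumann problem on $[-1+s,1-s]$. The derivative $z=y'$ vanishes at the endpoints and satisfies
$$\widetilde{\mathcal M}z:=\mathcal Mz+2\varepsilon\xi z'+\beta'z=f'.$$
For small $\varepsilon+\lambda$ we have $\beta'\ge0$, and both $\mathcal Mw$ and $\widetilde{\mathcal M}w$ are at least $(2\mu/3+\Lambda\xi^2)w$. The outward derivative of $w$ is positive. The maximum principle gives $|y|\le w/2$ and $|z|\le\Lambda w/2$. Now let $s\to0$.

For uniqueness, use the barrier $\Psi=C-\log(1-\xi^2)$. It tends to infinity at $\pm1$, and for large $C$,
$$\mathcal M\Psi=\frac{2\xi\beta-2\varepsilon(1+\xi^2)}{1-\xi^2}+\mu\Psi>0 .$$

(b) By symmetry, consider $\xi\ge\sigma$. The unique bounded solution is
$$y=n(1-\xi^2)^{-n/2}\int_\xi^1(1-s^2)^{n/2-1}f(s)\,ds .$$
The substitution $s=1-t(1-\xi)$ shows that it is Lipschitz. The kernel is positive and $Lw\ge\sigma w/2$, so $|y|\le(2/\sigma)\|f\|w$. The same argument applies to $(L+2\varepsilon\xi)y'=f'-y$, and gives $\Lambda^{-1}|y'|\le(4/\sigma)\|f\|w$. ∎

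### 4.2. The fixed-point map

Choose smooth cutoffs $\theta,\zeta$ with values in $[0,1]$ such that

- $\theta=0$ for $|\xi|\le\sigma$ and $\theta=1$ for $|\xi|\ge2\sigma$;
- $\zeta=1$ for $|\xi|\le2\sigma$ and $\zeta=0$ for $|\xi|\ge3\sigma$.

Put $K'=(6/\sigma)(1+\sup|\bar A_e|)$. Let $\mathcal C$ be the set of Lipschitz triples $(E,J,\omega)$, with $E,\omega$ defined on $[-1,1]$ and $J$ on $O$, such that
$$\|E\|\le\rho,\qquad\|J\|\le K'\rho,\qquad\|\omega\|\le K\rho,\qquad \omega=0\ \text{ for }|\xi|\ge3\sigma .$$
This set is convex, and compact in the uniform topology. We choose the parameters in the following order:
$$\Lambda\text{ large},\qquad\text{then }\rho\text{ small},\qquad\text{then }\varepsilon+\lambda\text{ small}.\tag{10}$$

Given a triple in $\mathcal C$, set
$$e=\bar e+E,\qquad j=\bar j+\theta J,\qquad R=\bar R+(1-\mu)\int_0^\xi E .$$
The function $\varphi(\xi)=\varphi(\xi,R(\xi),e(\xi))$ is close to $\bar\varphi$ in the Lipschitz norm. It is therefore bi-Lipschitz on $I$, with constants independent of $\Lambda$. Define $\chi\in C^{1,1}$ by
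$$\chi(\varphi(0))=0,\qquad \chi'=\omega\circ(\varphi|_I)^{-1}\ \text{ on }\varphi(I),\qquad\chi'=0\ \text{ elsewhere}.$$
Use $\kappa=\kappa_0+\chi$ to define $h,A,B$ on all of $[-1,1]$.

Let $G$ solve $G'=G(j-B)$. Fix its multiplicative constant by requiring (5) to hold after integration over $[0,1/\Lambda]$. Finally put
$$\mathcal R=f_1-L\bar j-\bar a_1\omega,\qquad \mathcal S=f_2-\mathcal M\bar e .$$
Both functions are Lipschitz, since no derivative of $E,J,\omega$ appears in them. Define the new triple by
$$\mathcal ME^*=\mathcal S,\qquad LJ^*=(1-\zeta)\mathcal R,\qquad \bar a_1\omega^*=-\zeta\mathcal R-\varepsilon(1-\xi^2)\theta'J,\tag{11}$$
with $\omega^*=0$ outside $I$.

A fixed point solves (4)–(6). Indeed, (4) holds by construction. Equation (9) and the normalization of $G$ give (5). Since $\theta(1-\zeta)=1-\zeta$,
$$L(\theta J)=(1-\zeta)\mathcal R-\varepsilon(1-\xi^2)\theta'J=\mathcal R+\bar a_1\omega=f_1-L\bar j,$$
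which is (6).

### 4.3. Existence of a fixed point

Write $o(\rho)$ for a function $y$ such that $\|y\|/\rho$ can be made arbitrarily small by (10), uniformly on $\mathcal C$. Constants $C$ in this subsection are independent of $\Lambda$. We use three elementary facts:

- $\big\|\int_0^\xi f\big\|\le C\Lambda^{-1/2}\sup(|f|/w)$.
- For a fixed smooth function $c$, we have $[cy]\le(|c|+C/\Lambda)[y]$.
- A function of Lipschitz norm $O_\Lambda(\rho^2+\varepsilon+\lambda)$ is $o(\rho)$.

The first fact gives $R-\bar R=o(\rho)$. On $I$ we have $\chi'(\varphi)=\omega$ and $\chi(\varphi)=\int_0^\xi\omega\varphi'$.

Outside $I$, the function $\varphi$ may return to $\varphi(I)$, so the correction of $\kappa$ acts there as well. The weight makes this effect small:
$$[\chi(\varphi)]+[\chi'(\varphi)]\le C\rho\,w(3\sigma)\le C\rho\exp(-7\Lambda\sigma^2)\,w\qquad\text{outside }I.$$
Hence $\chi(\varphi)=o(\rho)$ and $\chi'(\varphi)=\omega+o(\rho)$ on $[-1,1]$. Taylor's formula now yields
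$$A=\bar A+\bar A_eE+\bar a_1\omega+o(\rho),\qquad B=\bar B+\bar B_eE+\bar b_1\omega+o(\rho).$$

By the first fact again, $G=c_1(\bar G+o(\rho))$ for a constant $c_1$. The normalization says that the mean of $G$ on $[0,1/\Lambda]$ equals the mean of
$$\bar G+\xi E-(R-\bar R)+O_\Lambda(\varepsilon+\lambda).$$
On that interval $w\le3$ and $|\xi E|\le3\rho/\Lambda$. Thus $c_1=1+o(\rho)$ and $G=\bar G+o(\rho)$.

The limit equations are $\xi\bar j=\bar A-\mu$ and $\xi\bar e'+\mu\bar e=\bar G(\bar j-\bar B)$. Subtracting them, we obtain
$$\mathcal R=\bar A_eE+o(\rho),\qquad \mathcal S=\bar G\big(\theta J-\bar B_eE-\bar b_1\omega\big)+o(\rho).$$

By (7), $\|\omega^*\|\le K\rho$. By Lemma 6(b), $\|J^*\|\le K'\rho$. For $|\xi|\le\sigma$ we have $\theta=0$, so (7) gives $[\mathcal S]\le\mu\rho w/3$. For $|\xi|\ge\sigma$ and large $\Lambda$,
$$[\mathcal S]\le C\rho w\le\Lambda\xi^2\rho w/2 .$$
Lemma 6(a) then gives $\|E^*\|\le\rho$. So (11) maps $\mathcal C$ into itself.

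The map is continuous in the uniform topology. The inverses of $\varphi|_I$ are uniformly Lipschitz, so $\chi$ and $\chi'$ depend continuously on the triple. So does the normalization of $G$, after integrating the term $e'$ by parts. Continuity of $E^*$ and $J^*$ follows from compactness and the uniqueness statements in Lemma 6.

Schauder's theorem gives a fixed point. For small $\rho$, it satisfies $R<0<G$ and $\|\chi\|_{C^{1,1}}=O_\Lambda(\rho)<\eta/2$.

### 4.4. Smoothness

Suppose $e,J,\omega$ are locally $C^{s,1}$ away from $\pm1$, as they are for $s=0$. Then $\chi\in C^{s+1,1}$. The first two equations of (11) give $e,J\in C^{s+1,1}$ away from $\pm1$.

On $I$, the function $\mathcal R$ is affine in $\omega$, with coefficients that are smooth functions of $\xi,R,e,j,\chi(\varphi)$. Its slope is
$$(1-\varepsilon-\mu\lambda)a_1-\bar a_1-\lambda(1-\xi^2)jb_1,$$
which is small. We can therefore solve the last equation of (11) algebraically for $\omega$, and obtain $\omega\in C^{s+1,1}$. By induction, $\kappa$ is smooth.

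In (3), the functions $Du$, $m$ and $Dm$ are locally Lipschitz on $\mathbb R^{2n}\setminus\{0\}$, and (1) holds almost everywhere. Elliptic regularity makes $u$ and $m$ smooth there, including on $\{\xi=\pm1\}$. All smallness requirements depend only on $\gamma$ and $\eta$. This proves Proposition 4. ∎

## 5. Proof of Theorem 1

Let $n=\lfloor d/2\rfloor$. Since $\varepsilon+\lambda=(1+1/\alpha)/n$, Proposition 4 applies when $C_0$ is large. If $d$ is odd, replace $S$ by $\operatorname{diag}(I_n,-I_n,0)$ and take all functions constructed in this section independent of $x_d$.

**The Hamiltonian.** Let $\zeta_0$ be smooth, equal to $0$ on $[0,1/2]$ and to $1$ on $[1,\infty)$. Put
$$H(p)=H_\gamma(p)+\gamma^{-1}\zeta_0(|p|)\,|p|^\gamma\big(\kappa(\phi(p))-1\big).$$
Then $H=H^\kappa$ for $|p|\ge1$. The quantity $|p||D\phi|+|p|^2\|D^2\phi\|_{\rm op}$ is bounded by an absolute constant. Hence $H$ is $\eta$-close to $H_\gamma$ once $\|\kappa-1\|_{C^2}$ is small in terms of $\gamma$ and $\eta$ alone.

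**Integrability.** Enlarging $C_0$, assume $n>2+\gamma'+\gamma'/\alpha$. Every function that is $O(r^{-2-\gamma'-\gamma'/\alpha})$ is then locally square integrable. In the integrations by parts below, the boundary terms on $\{r=s\}$ are $O(s^{2n-1-\gamma'-\gamma'/\alpha})$ and vanish as $s\to0$. In particular, (1) holds across $\Sigma=\{r=0\}$ in distributions.

**Extension to the torus.** Keep the solution of Proposition 4 on a small ball where $|Du|\ge1$ and $\int m<1$. Extend it to a pair $(u_*,m_*)$ on $\mathbb T^{2n}$ that is smooth away from the origin, with $m_*>0$ and $\int m_*=1$. The function
$$f=\Delta m_*+\operatorname{div}(m_*DH(Du_*))$$
is smooth, has mean zero, and vanishes near the origin.

Solve $\Delta\psi=f$. Near the origin $D\psi$ is divergence free, so there $D\psi=\operatorname{div}\Omega$ for a smooth antisymmetric matrix field $\Omega$. Cut $\Omega$ off outside a smaller ball, and set
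$$W=-\frac{D\psi-\operatorname{div}\Omega}{m_*},\qquad V=-\Delta u_*+H(Du_*)+W\cdot Du_*-m_*^\alpha .$$
Both vanish near $\Sigma$, so both are smooth. Since $\operatorname{div}(m_*W)=-f$, the pair $(u_*,m_*)$ solves (S) with $\overline H=0$.

**No classical solution.** Let $\mathcal B(p,p')=H(p)-H(p')-DH(p')\cdot(p-p')\ge0$. For two pairs $(u,m)$ and $(\bar u,\bar m)$, define
$$\mathcal D=\int(m^\alpha-\bar m^\alpha)(m-\bar m)+m\,\mathcal B(D\bar u,Du)+\bar m\,\mathcal B(Du,D\bar u).\tag{12}$$
Suppose $(u,m,\overline H)$ is a classical solution, and take $(\bar u,\bar m)=(u_*,m_*)$. Following [LL], test the difference of the first equations with $m-m_*$, and the difference of the second equations with $u-u_*$. The terms containing $W$ cancel, and $\overline H$ drops out because the masses agree. The result is $\mathcal D=0$. Hence $m=m_*$, which is unbounded, a contradiction. ∎

## 6. Proof of Theorem 2

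In this section $\|\cdot\|$ is the norm of $L^2(\mathbb T^d)$.

### Step 1. A singular target

Let $\bar u=u_*$, $\bar b=DH(Du_*)$ and $\mathcal Lf=\Delta f+\operatorname{div}(f\bar b)$. The functions $\mathcal L^im_*$, $i\ge1$, are smooth, have mean zero, and vanish on a common neighbourhood of $\Sigma$.

Take a cutoff $\zeta_1$ equal to $1$ near $0$, and form the Borel sum
$$\bar m=m_*+\sum_{i\ge1}\frac{t^i}{i!}\,\zeta_1(t/s_i)\,\mathcal L^im_* .$$
If the $s_i$ are small enough, then $\bar m-m_*$ is smooth, $\bar m\ge c>0$, and $\int\bar m=1$. The functions
$$q=\bar m_t-\mathcal L\bar m,\qquad \bar V=-\Delta\bar u+H(D\bar u)-\bar m^\alpha$$
are smooth. Moreover, $q$ has zero spatial mean and vanishes to infinite order at $t=0$.

Suppose, for a contradiction, that (P) with $V=\bar V+F$ has a classical solution for every smooth $F$. The Lasry–Lions identity gives
$$\iint|m_{F_1}-m_{F_2}|^{1+\alpha}\le4T\|F_1-F_2\|_\infty .\tag{13}$$
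Thus $m_F$ is unique and depends continuously on $F$. We will find a smooth $F$ with $m_F(0)=m_*$.

Write $v=u-\bar u$, $z=m-\bar m$, $b=DH(Du)$ and $\Theta=1+|Du|+|D\bar u|$. Define $\mathcal D(t)$ by (12). Because $\gamma\ge2$, $\alpha\ge1$ and $\bar m\ge c$,
$$\|z\|^2+\|Dv\|^2+\int m\Theta^{\gamma-2}|Dv|^2\le C\mathcal D .\tag{14}$$
For $Y(t)=\int vz$, the equations give
$$-Y'=\mathcal D+\int Fz+\int vq.\tag{15}$$

### Step 2. A finite-dimensional feedback

Put
$$t_k=\min(1,T/2)/k,\qquad \ell_k=t_k-t_{k+1}\asymp k^{-2},\qquad I_k=\{t_{k+1}<|t|<t_k\}.$$
Let $\Pi_k$ be the projection onto spatial Fourier modes of frequency at most $1/\ell_k$.

Divide $I_k$ into intervals, called cells, of length comparable to $\ell_k^{d+6}$. On each cell let $\psi(t)$ be a rescaled copy of a fixed smooth bump, compactly supported in the cell, with $0\le\psi\le2$ and mean $1$. For $t$ in a cell $\mathcal J\subset I_k$, set
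$$\mathcal Az(t)=\frac1{|\mathcal J|}\int_{\mathcal J}\psi(s)\,\Pi_kz(s)\,ds .$$

For every $N$ there is a smooth $F=F_N$ satisfying
$$F=\ell_k^{-2}\psi\,\mathcal Az\ \text{ on }I_k\ \ (k\le N),\qquad F=0\ \text{ elsewhere},\tag{16}$$
where $z=m_F-\bar m$. Indeed, the right side is continuous in $F$ by (13). It ranges in a bounded subset of a finite-dimensional space, because $\|z(t)\|_{L^1}\le2$. So Brouwer's theorem applies.

For this $F$ and $k\le N$,
$$\int_{I_k}\!\int Fz=\ell_k^{-2}\int_{I_k}\|\mathcal Az\|^2\ge0 .$$
Define
$$\mathcal E_k=\int_{I_k}\Big(\mathcal D+\int Fz\Big)dt,\qquad \mathcal T_k=\sum_{i\ge k}\mathcal E_i,\qquad q_k=\sup_{|t|\le t_k}\|q(t)\|^2.$$
All constants below are independent of $N$ and $k$.

### Step 3. An energy bound

Let $\tilde m=\vartheta(t)m_0+(1-\vartheta(t))\bar m$, where $\vartheta$ is a cutoff with $\vartheta(-T)=1$ and $\vartheta=0$ for $t\ge-t_1$. Testing the first equation of (P) with $m-\tilde m$ gives
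$$
\begin{aligned}
&\iint(m^\alpha+\bar V+F)(m-\tilde m)+m\big(b\cdot Du-H(Du)\big)+\tilde mH(Du)\\
&\qquad=\int u_T(\tilde m-m)(T)-\iint\big(u\tilde m_t+Du\cdot D\tilde m\big).
\end{aligned}
$$
Since $\tilde m_t$ has zero spatial mean, the right side is at most $C+C\|Du\|_{L^2_{x,t}}$. Also $\tilde m\ge c$, $\tilde m\in L^{1+\alpha}$, and $\tilde m=\bar m$ on the support of $F$. Young's inequality therefore gives
$$\iint m^{1+\alpha}+\iint(m+\tilde m)|Du|^\gamma+\iint Fz\le C.$$
As $|D\bar u|^\gamma\le C\bar m^\alpha$, we conclude that
$$\mathcal T_1+\int_{-t_1}^{t_1}\!\int m\Theta^\gamma\le C.\tag{17}$$

### Step 4. Low frequencies

We have $z_t=\Delta z+\operatorname{div}(mb-\bar m\bar b)-q$. By (14),
$$\|mb-\bar m\bar b\|_{L^1}\le\|z\|\|\bar b\|+C\int m\Theta^{\gamma-2}|Dv|\le C\mathcal D^{1/2}\Big(1+\int m\Theta^\gamma\Big)^{1/2}.$$
Use (17) and $\|\Pi_kf\|\le C\ell_k^{-d/2}\|f\|_{L^1}$. On each cell $\mathcal J\subset I_k$ we obtain
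$$\sup_{\mathcal J}\|\Pi_kz-\mathcal Az\|\le\int_{\mathcal J}\|\Pi_kz_t\|\le C\ell_k^{-d/2-2}\Big(\int_{\mathcal J}\big(\mathcal D+\|q\|^2\big)\Big)^{1/2}.$$
Square this, multiply by $\ell_k^{-2}|\mathcal J|\asymp\ell_k^{d+4}$, and sum over the cells. This yields
$$\ell_k^{-2}\int_{I_k}\|\Pi_kz\|^2\le C(\mathcal E_k+q_k)\qquad(k\le N).\tag{18}$$

### Step 5. Decay

Since $z$ has mean zero, splitting into low and high frequencies gives
$$|Y|\le C\|Dv\|\big(\|\Pi_kz\|+\ell_k\|z\|\big)\le C\ell_k\big(\mathcal D+\ell_k^{-2}\|\Pi_kz\|^2\big).$$
Together with (16) and (18), this implies
$$\ell_k^{-1}\int_{I_k}|Y|+\int_{I_k}\Big|\int Fz\Big|\le C(\mathcal E_k+q_k)\qquad(k\le N).$$
Also $|\int vq|\le\frac12\mathcal D+C\|q\|^2$, since $q$ has mean zero.

Integrate (15) over $(-s,s)$ and average over $s\in(t_{k+1},t_k)$. We get
$$\mathcal T_{k+1}\le C(\mathcal E_k+q_k)=C(\mathcal T_k-\mathcal T_{k+1}+q_k).$$
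Thus $\mathcal T_{k+1}\le\frac C{C+1}(\mathcal T_k+q_k)$. The sequence $q_k$ decays faster than every power of $k$. With (17), it follows that
$$\mathcal T_k\le C_Mk^{-M}\qquad\text{for all }M\text{ and all }k\le N.\tag{19}$$

### Step 6. Conclusion

On $I_k$, the frequencies, the inverse cell lengths and the gain $\ell_k^{-2}$ are all polynomial in $k$. Hence each $C^s$ norm of $F_N$ on $\mathbb T^d\times I_k$ is at most $C_sk^{C_s}\mathcal E_k^{1/2}$. By (19), $(F_N)$ is bounded in every $C^s$. A subsequence therefore converges to a smooth $F$.

By (13), (14) and (19), the corresponding classical solution satisfies
$$\int_{I_k}\|m_F-\bar m\|_{L^1}\,dt\le C_Mk^{-M}\qquad\text{for all }k\text{ and }M.$$
Divide by $|I_k|$ and let $k\to\infty$. This gives $m_F(0)=m_*$, which is unbounded, a contradiction. ∎

## 7. Proof of Theorem 3

Assumptions A1–A4 of [PV] imply
$$c|p|^\gamma-C\le\mathcal H,\qquad |\mathcal H|+|D_x\mathcal H|\le C(1+|p|^\gamma),\qquad|D_p\mathcal H|\le C(1+|p|^{\gamma-1}).$$
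We bound $M=\|Du\|_\infty$ for smooth solutions in terms of these constants and $d$.

Suppose $M\to\infty$ along a sequence. The drift in the equation for $m$ is $O(M^{\gamma-1})$. Harnack's inequality therefore holds with a uniform constant on balls of radius $M^{1-\gamma}$. Chaining such balls from a point where $m=1$ gives
$$\|\log m\|_\infty\le CM^{\gamma-1}.$$
Evaluating the first equation at the extrema of $u$ gives the same bound for $|\overline H|$.

Choose $x_0$ with $|Du(x_0)|=M$, and set $U(y)=M^{\gamma-2}\big(u(x_0+M^{1-\gamma}y)-u(x_0)\big)$. Then $|DU|\le|DU(0)|=1$ and
$$\Delta U=M^{-\gamma}\mathcal H(x_0+M^{1-\gamma}y,MDU)+O(1/M).$$
A subsequence converges in $C^1_{\rm loc}$ to an entire solution of $\Delta U=H_\infty(DU)$. Here $H_\infty$ is Lipschitz on the unit ball and $H_\infty(p)\ge c|p|^\gamma$.

Let $\nu=DU(0)$. The function $\partial_\nu U$ satisfies $|\Delta\partial_\nu U|\le C|D\partial_\nu U|$ and attains its maximum $1$ at the origin. By the strong maximum principle it is constant, so $DU\equiv\nu$. Then $0=H_\infty(\nu)\ge c$, a contradiction.

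Thus $Du$ is bounded, and so is $\log m$ by Harnack's inequality. Elliptic regularity then bounds all derivatives of $u$ and $m$. These bounds are uniform along the homotopy $s\mathcal H+(1-s)(1+|p|^2)^{\gamma/2}$, $0\le s\le1$.

The continuation argument of [PV, Appendix A] produces a smooth solution from such uniform bounds. It uses the restriction on $\gamma$ only to obtain them. Uniqueness follows from the Lasry–Lions identity. ∎
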